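\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[Sharp eigenvalue estimates for differential form Laplacians]
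{Sharp eigenvalue estimates for differential form Laplacians under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemannian manifold with Ricci curvature bounded below, we bound the positive eigenvalues of the Hodge Laplacian from above, in every degree. The leading term of the bound is exactly the one in Weyl's law. The remainder has the optimal order, both in the index of the eigenvalue and in the volume, which may be arbitrarily small. For functions the estimate is two-sided, and gives Weyl's law with a uniform sharp remainder.
\end{abstract}

\maketitle

\section{Introduction} \label{sec1}

Let $M$ be a closed connected Riemannian manifold of dimension $n \ge 2$. Write $\lambda_{1,p} \le \lambda_{2,p} \le \ldots$ for the positive eigenvalues of the Hodge Laplacian $\triangle_p$ on $p$-forms, repeated according to multiplicity. Cheng \cite{Cheng} bounded $\lambda_{k,0}$ from above using the diameter and a lower Ricci curvature bound. For forms, Lott proved the following.

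\begin{theorem}[Lott {\cite[Theorem 1.3]{Lott}}] \label{lott}
If $M$ has diameter $D$, sectional curvature at least $K$ and volume at least $v > 0$, then for all $k$ and $p$,
\[
\lambda_{k,p} \le C(n, KD^2, vD^{-n}) \, \frac{k^{2/n}}{D^2}.
\]
\end{theorem}

We replace sectional curvature by Ricci curvature, obtain the best possible coefficient of $k^{2/n}$, and find the optimal order of the remainder. Let $\omega_n$ be the volume of the unit ball in $\R^n$.

\begin{theorem} \label{main}
Suppose that $\Ric_M \ge -R^{-2}$ and that $M$ is covered by $P$ balls of radius $R$. Then for all $k \ge 1$ and $0 \le p \le n$,
\begin{equation} \label{maineq}
\sqrt{\lambda_{k,p}} \le 2\pi \left( \frac{k}{\binom{n}{p} \omega_n \vol(M)} \right)^{1/n} + C_n \frac{P R^{n-1}}{\vol(M)},
\end{equation}
where $C_n$ depends only on $n$.
\end{theorem}

Taking $R = \min(D, |K|^{-1/2})$ and using volume comparison gives a statement in the format of Theorem \ref{lott}.

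\begin{corollary}
If $M$ has diameter $D$ and $\Ric_M \ge K$, then (\ref{maineq}) holds with the last term replaced by $C(n, KD^2) D^{n-1}/\vol(M)$.
\end{corollary}

Theorem \ref{main} comes from an estimate on the counting function. Put $w_n = (2\pi)^{-n} \omega_n$ and $N_p(\Lambda) = \#\{k : \lambda_{k,p} \le \Lambda^2\}$. Note that harmonic forms are not counted.

\begin{theorem} \label{count}
Under the hypotheses of Theorem \ref{main}, for all $\Lambda > 0$ and all $p$,
\begin{equation} \label{lowercount}
N_p(\Lambda) \ge \binom{n}{p} w_n \vol(M) \Lambda^n - C_n P (R\Lambda)^{n-1}.
\end{equation}
For functions, if $\Lambda \ge R^{-1}$ then
\begin{equation} \label{twosided}
\left| N_0(\Lambda) - w_n \vol(M) \Lambda^n \right| \le C_n P (R\Lambda)^{n-1}.
\end{equation}
\end{theorem}

Volumes and function eigenvalues converge under noncollapsed limits \cite{CC1,CC3}. Hence Weyl's law holds with remainder $O(\Lambda^{n-1})$ on every compact noncollapsed Ricci limit space.

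\begin{remark} \label{sharp}
For every $n$ and $p$, both terms in (\ref{maineq}) are optimal. The first is asymptotic to $\sqrt{\lambda_{k,p}}$ on each manifold. On the round sphere, the second cannot be replaced by a quantity that tends to zero as $k \to \infty$. On collapsing flat tori, it is attained up to a dimensional factor. See Subsection \ref{subsec5.3}.
\end{remark}

\begin{remark}
We do not prove lower bounds on $\lambda_{k,p}$ for $p > 0$. If harmonic forms were counted then the analog of (\ref{twosided}) would be false for $n=4$ and $p=2$, by Perelman's examples \cite{Perelman}. The constant $C_n$ is not explicit. Theorem \ref{main} does not contain Lott's estimate in terms of $s$-strainers \cite[Theorem 1.6]{Lott} when $s < n$.
\end{remark}

Before Theorem \ref{lott}, Dodziuk \cite{Dodziuk} had obtained upper bounds using two-sided sectional curvature bounds and the injectivity radius. Lott remarked that a lower Ricci bound was not expected to suffice when $2 \le p \le n-2$ \cite[Remark 1.10]{Lott}. Recently, Bhattacharya--Maity \cite{BM} and Bhattacharya--Maity--Tiwari \cite{BMT} gave estimates from lower bounds on the Ricci curvature and the injectivity radius. Lebedeva \cite{Lebedeva} derived two-sided bounds under the hypotheses of Theorem \ref{lott} from biLipschitz stability. These results control eigenvalues up to a multiplicative constant. On a fixed smooth manifold, the remainder $O(\Lambda^{n-1})$ for functions is the classical result of Levitan, Avakumovi\'c and H\"ormander \cite{Hormander}. On noncollapsed Ricci limit spaces the leading term is known \cite{AHT,ZZ}. As far as we know, the uniform remainder in Theorem \ref{count} is new even for functions.

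The classical proofs of the sharp remainder use geometric optics, for a time less than the injectivity radius. Our main tool is a version of geometric optics that ignores the cut locus. The phase solves a viscous eikonal equation. The amplitude solves a transport equation with absorption, which removes the rays that are about to stop minimizing. The squared $L^2$-norm of the error is linear in the volume deficit of a ball, uniformly in the frequency. The key estimate pairs Bochner's formula with a solution of the adjoint equation. This device is Evans's adjoint method \cite{Evans}, and a related Hessian bound under a lower Ricci bound is due to Gigli and Tamanini \cite{GT}.

In a noncollapsed ball, the mean volume deficit at scale $s$ is $O(s^{3/2})$. Because $\frac32 > 1$, the errors can be summed over all scales. This gives a local Weyl law for functions, which we transfer to forms using almost parallel frames. Finally, we remove the volume assumption by covering a unit ball with noncollapsed balls whose radii satisfy $\sum_i R_i^{n-1} \le C_n$.

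Section \ref{sec2} treats the frames and the volume deficit. Section \ref{sec3} constructs the parametrix. Section \ref{sec4}, which is independent of these, proves the covering theorem. Section \ref{sec5} contains the proofs of Theorems \ref{main} and \ref{count}, and the examples.

\section{Geometry of a noncollapsed ball} \label{sec2}

This section measures how close to Euclidean the small balls inside a noncollapsed ball are, on average. Subsection \ref{subsec2.1} does this for harmonic coordinates. Subsections \ref{subsec2.2} and \ref{subsec2.3} deduce estimates on frames and on volumes.

We assume that $\Ric \ge -\kappa_0$ and $\vol B(o,1) \ge v$, where $\kappa_0 = \kappa_0(n) \in (0, \frac12]$ will be fixed in Lemma \ref{optics}. Unless we say otherwise, $C$ and $c$ are positive constants that depend on $n$ and $v$. Thus $c\rho^n \le \vol B(x,\rho) \le C\rho^n$ when $\rho$ and $d(o,x)$ are bounded.

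On functions we write $\Delta = \dv \nabla$ and $P_t = e^{t\Delta}$, with kernel $H_t(x,y)$. We freely use volume and Laplacian comparison, and the Poincar\'e and mean value inequalities on balls. For $t \le 1$ we have \cite{LY,SC,BGL}
\begin{gather} \label{heat}
H_t + \sqrt{t} \, |\nabla H_t| + t |\Delta H_t| \le \frac{C_n \, e^{-d(x,y)^2/5t}}{\vol B(x, \sqrt{t})}, \\
|\nabla P_t f|^2 \le C_n t^{-1} P_t |f|^2. \label{reverse}
\end{gather}
A {\em good cutoff} for $B(x,\rho)$ is a smooth $\zeta : M \to [0,1]$ that is one on $B(x,\rho)$, is supported in $B(x,2\rho)$, and has $\rho |\nabla \zeta| + \rho^2 |\Delta \zeta| \le C$. These exist for bounded $\rho$ \cite{CC0}. We also need two facts from Cheeger--Colding theory.

\begin{enumerate}
\item[(A)] Given $\epsilon > 0$, the following holds for small $\epsilon' > 0$. If $\rho \le (\epsilon')^2$ and $\vol B(y, \rho/\epsilon') \ge (1-\epsilon') \omega_n (\rho/\epsilon')^n$, then there is a harmonic $u : B(y, 20\rho) \to \R^n$ for which $\sum_{a,b} |\langle \nabla u^a, \nabla u^b \rangle - \delta^{ab}|^2$ has mean at most $\epsilon$. See \cite{CC0,Colding} and \cite[Lemma 1.21]{CN15}.
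\item[(B)] For $\rho \le 1$, the set of $y \in B(o,8)$ with $\vol B(y,\rho) < (1-\epsilon) \omega_n \rho^n$ has volume at most $C(n,v,\epsilon) \rho^{7/4}$. This is the Cheeger--Naber estimate \cite{CN13} for the quantitative stratum of codimension two, combined with volume convergence and the absence of codimension-one singularities \cite{CC1}.
\end{enumerate}

\subsection{Harmonic coordinates} \label{subsec2.1}

For a harmonic map $u$ to $\R^n$, put
\[
\Gamma_u = \left( \langle \nabla u^a, \nabla u^b \rangle \right)_{a,b}, \qquad
Q_u = \sum_a \left( |\nabla^2 u^a|^2 + (\Ric + g)(\nabla u^a, \nabla u^a) \right).
\]
Bochner's formula says that $Q_u = \frac12 \Delta \tr \Gamma_u + \tr \Gamma_u$. For $\rho \le 1$, define
\[
\alpha(x,\rho) = \inf_u \int_{B(x,8\rho)} \left( |\Gamma_u - I|^2 + \rho^2 Q_u \right),
\]
where $u$ ranges over harmonic maps $B(x,8\rho) \to \R^n$. Since $Q_u \ge \frac12 \tr \Gamma_u$, and $u=0$ is allowed, we have $0 < \alpha(x,\rho) \le n \vol B(x,8\rho)$. Fix $u_{x,\rho}$ whose integral is at most $2\alpha(x,\rho)$. By the mean value inequality, $|\nabla u_{x,\rho}| \le C$ on $B(x,4\rho)$.

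Choose a maximal $\rho$-separated subset of $M$ and let $X_\rho$ be its intersection with $B(o, 2+4\rho)$. Put $A(\rho) = \sum_{x \in X_\rho} \alpha(x,\rho)$.

\begin{lemma} \label{decay}
For $\rho \le 1$ we have $A(\rho) \le C \rho^{5/3}$.
\end{lemma}
\begin{proof}
Let $\delta \in (0, \frac18)$. Call $x \in X_\rho$ good if $\alpha(x,\rho) \le \epsilon \rho^n$, where $\epsilon$ is small in terms of $\delta$. Suppose that $x$ is good and $y \in X_{\delta\rho} \cap B(x,\rho)$. Put $u = u_{x,\rho}$. The mean $\overline{\Gamma}$ of $\Gamma_u$ over $B(y, 8\delta\rho)$ satisfies $|\overline{\Gamma} - I| \le \frac12$. Using the competitor $\overline{\Gamma}^{-1/2} u$ and the Poincar\'e inequality,
\[
\alpha(y, \delta\rho) \le C \delta^2 \rho^2 \int_{B(y, 8\delta\rho)} Q_u.
\]
These balls have bounded overlap. So the sum of $\alpha(y,\delta\rho)$ over $X_{\delta\rho} \cap B(x,\rho)$ is at most $C_1 \delta^2 \alpha(x,\rho)$, with $C_1$ independent of $\delta$. If $x$ is not good then the same sum is at most $C\rho^n$.

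Suppose that some $y \in B(x,\rho/2)$ satisfies the hypothesis of (A). For the resulting map $u$, integrating Bochner's formula against a good cutoff gives
\[
\rho^2 \int_{B(x,8\rho)} Q_u \le C \int_{B(x,16\rho)} |\tr \Gamma_u - n| + C\rho^{n+2}.
\]
Thus $x$ is good, if $\epsilon'$ is small enough. By (B), the number of points of $X_\rho$ that are not good is at most $C(\delta) \rho^{7/4 - n}$. Hence
\[
A(\delta\rho) \le C_1 \delta^2 A(\rho) + C(\delta) \rho^{7/4}.
\]
Choose $\delta$ with $C_1 \delta^2 \le \frac12 \delta^{5/3}$ and iterate, starting from $A \le C$.
\end{proof}

\subsection{Frames} \label{subsec2.2}

Given Lipschitz functions $\gamma_1, \gamma_2, \ldots : M \to [0, \frac{\pi}{2}]$, put
\begin{equation} \label{angles}
g_i = \prod_{l \le i} \cos \gamma_l, \qquad f_i = g_{i-1} \sin \gamma_i,
\end{equation}
with $g_0 = 1$. Then $f_i^2 + g_i^2 = g_{i-1}^2$ and $|\nabla f_i|^2 + |\nabla g_i|^2 = |\nabla g_{i-1}|^2 + g_{i-1}^2 |\nabla \gamma_i|^2$. Therefore
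\begin{equation} \label{telescope}
\sum_{l \le i} f_l^2 = 1 - g_i^2, \qquad
\sum_{l \le i} |\nabla f_l|^2 \le \sum_{l \le i} g_{l-1}^2 |\nabla \gamma_l|^2.
\end{equation}

Let $\chi : M \to [0,1]$ be a Lipschitz function that vanishes outside $B(o,1)$. Whenever $\chi$ appears, constants may also depend on an upper bound for its Lipschitz constant.

\begin{proposition} \label{frames}
There are Lipschitz $p$-forms $\xi_1, \xi_2, \ldots$ on $M$ such that pointwise,
\begin{equation} \label{bessel}
\sum_j \langle \omega, \xi_j \rangle^2 \le \chi^2 |\omega|^2
\end{equation}
for every $p$-form $\omega$. For each $\eta \ge 1$ there is a finite index set $J(\eta)$ such that
\begin{enumerate}
\item $\sum_{j \in J(\eta)} |\xi_j|^2 = \binom{n}{p} \chi^2$ outside a set of volume at most $C\eta^{-3/2}$, and
\item $\sum_{j \in J(\eta)} \int_M |\nabla \xi_j|^2 \le C \eta^{1/2}$.
\end{enumerate}
\end{proposition}
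\begin{proof}
List the pairs $(\rho,x)$, with $\rho \in \{1, \frac12, \frac14, \ldots\}$ and $x \in X_\rho$, in order of decreasing $\rho$. For the $i^{th}$ pair put $u = u_{x,\rho}$. Let $\gamma_i$ be $\frac{\pi}{2}$ times the product of a cutoff in $d(x,\cdot)/\rho$ and a cutoff in $|\Gamma_u - I|$. We arrange that $\gamma_i = \frac{\pi}{2}$ on $B(x,\rho) \cap \{|\Gamma_u - I| \le \frac14\}$, that $\gamma_i$ is supported in $B(x,2\rho) \cap \{|\Gamma_u - I| \le \frac12\}$, and that $|\nabla \gamma_i| \le C(\rho^{-1} + |\nabla^2 u|)$.

On the support of $\gamma_i$, the coframe $\Gamma_u^{-1/2} du$ is orthonormal. Its wedge products give an orthonormal basis $\{\beta_{i,I}\}_I$ of the $p$-forms, with $|\nabla \beta_{i,I}| \le C|\nabla^2 u|$. Let the $\xi_j$ be the forms $\chi f_i \beta_{i,I}$, and let $J(\eta)$ label those with $\rho \ge \eta^{-1}$. Then (\ref{bessel}) follows from (\ref{telescope}).

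Once all pairs of scale $\rho$ have been listed, $g_i$ vanishes on $B(o,1)$ outside a set of volume $CA(\rho)$, by Chebyshev's inequality. This gives (1). By (\ref{telescope}) and bounded overlap at each scale, the sum in (2) is at most
\[
C + C \sum_{\eta^{-1} \le \rho \le 1/2} \rho^{-2} \left( A(\rho) + A(2\rho) \right) \le C\eta^{1/2}. \qedhere
\]
\end{proof}

\subsection{Volume deficit} \label{subsec2.3}

Given $x \in M$, write $r = d(x,\cdot)$. Put $G_t(r) = (4\pi t)^{-n/2} e^{-r^2/4t}$ and
\[
Z_t(x) = \int_M G_t(r), \qquad \vartheta(x,t) = t + |1 - Z_t(x)|.
\]
In this subsection $t$ is at most a fixed dimensional constant. By Bishop's inequality, $Z_t \le 1 + Ct$.

Bru\`e, Mondino and Semola \cite{BMS} showed that the mean volume deficit at scale $s$ is $o(s)$. We need a power saving. We get it from the Nash entropy and the Fisher information of the heat kernel, viewed as functions of the pole. These were used to study volumes by Bamler \cite{Bamler} and Ge \cite{Ge}.

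\begin{proposition} \label{deficit}
We have $\int_{B(o,1)} \vartheta(x,t) \, dx \le C t^{3/4}$.
\end{proposition}
\begin{proof}
We can assume that $t \le 1$. Put
\[
\cN_t(x) = \frac{n}{2} \log(4\pi e t) + \int_M H_t \log H_t \, dy, \qquad
I_t(x) = \int_M \frac{|\nabla_x H_t|^2}{H_t} \, dy.
\]
The heat equation gives $(\partial_t - \Delta) \cN_t = \frac{n}{2t} - I_t$. The short-time expansion gives $\cN_t \to 0$ as $t \to 0$. Laplacian comparison gives $\int H_t r^2 \le 2nt + Ct^2$. Hence by Jensen's inequality,
\[
1 - Z_t \le -\log Z_t \le \int_M H_t \log \frac{H_t}{G_t(r)} \le \cN_t + Ct.
\]
So $0 \le \vartheta \le \cN_t + Ct$. Also $\cN_t \le C$ on $B(o,2)$, by (\ref{heat}). After integrating the equation for $\cN_t$ against a good cutoff, it remains to show that
\begin{equation} \label{fisher}
\int_{B(o,2)} (n - 2tI_t)_+ \le C t^{3/4}.
\end{equation}

Put $\rho = t^{9/20}$. Take $x \in X_\rho$, put $u = u_{x,\rho}$, and let $\zeta$ be a good cutoff for $B(x,2\rho)$. Suppose that $y \in B(x,\rho)$ and $|\Gamma_u(y) - I| \le \frac12$. Put $f = \Gamma_u(y)^{-1/2} (u - u(y))$. The vectors $e_a = \nabla f^a(y)$ are orthonormal.

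The derivatives of $\zeta$ vanish on $B(y,\rho)$, and $\rho^2/t = t^{-1/10}$. Hence (\ref{heat}) and Duhamel's formula give $e_a P_t(\zeta f^a) = 1 + O(t^2)$. For smooth $w$ bounded by $C$ on $B(x,4\rho)$, and $\tau \le t$, they also give
\[
P_\tau(\zeta w)(y) = w(y) + \int_0^\tau P_{\tau'}(\zeta \Delta w)(y) \, d\tau' + O(t^2).
\]
(Here the term $\langle \nabla \zeta, \nabla w \rangle$ is integrated by parts.) Apply this to $w = |\nabla f^a|^2$, which has $\Delta w \le CQ_u$, and then to $w = (f^a)^2$. The result is
\[
P_t \left( (\zeta f^a)^2 \right)(y) \le 2t \left( 1 + Cq(y) + Ct \right), \qquad
q = \int_0^t P_\tau(\zeta Q_u) \, d\tau.
\]
By the Cauchy--Schwarz inequality,
\[
2tI_t(y) \ge 2t \sum_a \frac{(e_a P_t(\zeta f^a))^2}{P_t((\zeta f^a)^2)(y)} \ge n - Cq(y) - Ct.
\]
Now $\int_M q \le 2t\rho^{-2} \alpha(x,\rho) \le 2\alpha(x,\rho)$. The excluded points of $B(x,\rho)$ have volume at most $C\alpha(x,\rho)$. So the left side of (\ref{fisher}) is at most $C(A(\rho) + t)$, and Lemma \ref{decay} applies.
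\end{proof}

By Laplacian comparison, $\nu_x = n + \kappa_0 r^2/2 - \Delta(r^2/2)$ is a nonnegative measure. Let $S_x(r) \, dr$ be the pushforward of the volume measure under $d(x,\cdot)$.

\begin{lemma} \label{linear}
Each of the following is at most $C\vartheta(x,t)$:
\[
\int_M G_{t/2}(r) \, d\nu_x, \quad \| H_t(x,\cdot) - G_t(r) \|_{L^1}, \quad
\int_0^\infty G_t(r) \left| S_x(r) - n\omega_n r^{n-1} \right| dr.
\]
\end{lemma}
\begin{proof}
As distributions,
\begin{equation} \label{gauss}
(\partial_\tau - \Delta) G_\tau(r) = -\frac{1}{2\tau} G_\tau(r) \left( \nu_x - \kappa_0 r^2/2 \right).
\end{equation}
Since $\int G_\tau r^2 \le C\tau$, integrating (\ref{gauss}) gives $\int_0^t \int G_\tau \, d\nu_x \, \frac{d\tau}{\tau} \le C\vartheta(x,t)$. The first bound follows because $G_\tau \ge 2^{-n/2} G_{t/2}$ for $\tau \in [t/2,t]$. The second follows from (\ref{gauss}) and Duhamel's formula. In the third, the integral without absolute values is $Z_t - 1$, and by Bishop's inequality the positive part contributes at most $Ct$.
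\end{proof}

\section{A parametrix for the resolvent} \label{sec3}

Here we approximate the resolvent of the function Laplacian at high frequency. Subsection \ref{subsec3.1} produces a phase and an amplitude at a single scale. Subsection \ref{subsec3.2} combines the scales.

\subsection{Phase and amplitude} \label{subsec3.1}

In this subsection there is no volume assumption, and constants depend only on $n$. The parameter $\ell$ plays the role of the frequency.

\begin{lemma} \label{optics}
There are $\kappa_0, c_0 \in (0,\frac12]$ and $C$, depending only on $n$, for which the following is true. Suppose that $\Ric \ge -\kappa$ with $0 \le \kappa \le \kappa_0$. Given $x \in M$ and $\ell \ge 1$, put
\[
h_0 = \tfrac12 d(x,\cdot)^2, \qquad \nu = n + \kappa h_0 - \Delta h_0 \ge 0, \qquad
\theta = \kappa + \int_M e^{-c_0 h_0} \, d\nu.
\]
Then there are $h \in C^2(M)$ with $c_0 h_0 - C \le h \le h_0$, and a $C^2$-function $a : \{h < 3\} \to (0,1]$, such that
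\begin{equation} \label{opticseq}
\int_{\{h \le 2\}} \left( W + (1-a) + a^2 W^2 + \langle \nabla h, \nabla a \rangle^2 + \ell^{-2} (\Delta a)^2 \right) \le C\theta,
\end{equation}
where $W = |\Delta h - n| + \ell \left| 2h - |\nabla h|^2 \right| + \ell (h_0 - h)$.
\end{lemma}
\begin{proof}
{\em Step 1: the phase.} Put $m = 2n+4$. We solve
\begin{equation} \label{HJ}
n + \kappa h - \Delta h = \ell \left( 2h_0 - |\nabla h|^2 + m(h_0 - h) \right)
\end{equation}
on $M$. In terms of $f = e^{-\ell h}$, this is
\[
\Delta f = (\ell m + \kappa) f \log f + \ell \left( \ell(m+2) h_0 - n \right) f.
\]
Small positive constants are subsolutions and large constants are supersolutions. So there is a solution. As $h_0$ is Lipschitz, $h \in C^{2,1/2} \cap W^{3,2}$.

Let $U$ be the common value of the two sides of (\ref{HJ}), and put $q = h_0 - h$. Both functions are Lipschitz. Since $|\nabla h_0|^2 = 2h_0$ almost everywhere,
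\begin{equation} \label{qeq}
\Delta q = \kappa q + U - \nu, \qquad
\ell^{-1} U = 2 \langle \nabla h, \nabla q \rangle + |\nabla q|^2 + mq.
\end{equation}
Thus $\Delta q - \ell \langle \nabla(h + h_0), \nabla q \rangle \le (\ell m + \kappa) q$ weakly. The maximum principle gives $q \ge 0$.

By (\ref{heat}), each of $|P_1 h_0 - h_0|$, $|\nabla P_1 h_0|$ and $|\Delta P_1 h_0|$ is at most $C(1 + \sqrt{h_0})$. Substitute $2c_0 P_1 h_0 - C'$ for $h$ in (\ref{HJ}), with $C'$ large. The left side minus the right side is then at most $\ell (Cc_0 h_0 + C - mC' - (m+2)h_0)$. This is negative if $c_0$ is small and $C'$ is large. By comparison, $h \ge 2c_0 P_1 h_0 - C' \ge c_0 h_0 - C$. Fix $\widehat{h} = h + C$ with $\widehat{h} \ge 1 + c_0 h_0$.

{\em Step 2: Bochner's formula.} Put $\cL_\pm = \frac{1}{2\ell} \Delta \pm \langle \nabla h, \nabla \cdot \rangle$ and $T = \nabla^2 h - g$. Using $\Delta h = n + \kappa h - U$, we have weakly
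\[
\tfrac12 \Delta |\nabla h|^2 \ge |\nabla^2 h|^2 - \langle \nabla h, \nabla U \rangle
= |T|^2 + n + 2\kappa h - 2U - \langle \nabla h, \nabla U \rangle.
\]
Taking the Laplacian of $\frac{1}{2\ell} U = h_0 - \frac12 |\nabla h|^2 + \frac{m}{2} q$, and dropping the terms with $\nu$, gives
\[
\cL_- U \le -|T|^2 + (n+4) U + \kappa \left( h_0 - 2h + \tfrac{m}{2} q \right)
\le -|T|^2 + (n+4) U + C_2 \kappa \widehat{h}
\]
for some $C_2 = C_2(n)$. Also $\cL_- \widehat{h} \le \frac{n+1}{2} \widehat{h} - \frac{1}{2\ell} U$. Put $\widehat{U} = U + C_2 \kappa \widehat{h}$ and $\beta = n + 4 - \frac{C_2 \kappa}{2\ell}$. If $\kappa_0$ is small then $\beta \ge n+3$, and so
\begin{equation} \label{Uhat}
\cL_- \widehat{U} \le -|T|^2 + \beta \widehat{U}.
\end{equation}
The maximum principle gives $\widehat{U} \ge 0$. By (\ref{HJ}), it follows that $|\nabla h| \le C$ and $|\Delta h| \le C\ell$ on $\{h \le 4\}$.

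{\em Step 3: $L^1$-bounds.} If $\kappa_0$ is small then
\[
|\nabla h|^2 - \Delta h = 2h_0 + mq + (1 - \ell^{-1}) U - n - \kappa h
\ge 2h_0 - n - C\kappa \widehat{h} \ge -(n+1).
\]
Integration by parts gives
\[
\int e^{-h} \Delta q = \int e^{-h} \langle \nabla h, \nabla q \rangle
= \int e^{-h} q \left( |\nabla h|^2 - \Delta h \right) \ge -(n+1) \int e^{-h} q.
\]
With (\ref{qeq}), this yields the two inequalities
\[
\ell \int e^{-h} \left( |\nabla q|^2 + 2q \right) \le \int e^{-h} U
\le \int e^{-h} \, d\nu + \frac{1}{2\ell} \int e^{-h} U.
\]
So $0 \le \int e^{-h} U \le C\theta$. By Bishop's inequality, $\int e^{-h} \widehat{h} \le C$. Put $V = \widehat{U} + \ell q \ge 0$. We have shown that
\begin{equation} \label{L1}
\int_{\{h \le 4\}} \left( V + \ell |\nabla q|^2 \right) \le C\theta.
\end{equation}
On $\{h \le 4\}$ we have $W \le C(V + \kappa)$ and, for small $\kappa_0$, also $\Delta h \ge -V$. By (\ref{qeq}), $\cL_-(\ell q) \le \ell |\nabla q|^2 + C\ell q$. Adding (\ref{Uhat}) gives
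\begin{equation} \label{Veq}
\cL_- V \le -|T|^2 + CV + \ell |\nabla q|^2.
\end{equation}

{\em Step 4: the amplitude.} Choose an open set $\Omega$ with smooth, possibly empty, boundary such that $\{h \le 3\} \subset \Omega \subset \{h < 4\}$. Solve the linear problem
\begin{equation} \label{aeq}
\cL_+ a = Va + a - 1 \text{ on } \Omega, \qquad a = 1 \text{ on } \partial\Omega.
\end{equation}
Then $a \in C^2(\overline{\Omega})$, and $0 < a \le 1$ by the maximum principle. The function $b = 1-a$ satisfies $-\cL_+ b + b = Va$, and its outward normal derivative is nonpositive. Integrating this equation against $1$ and against $b$ gives
\[
\int_\Omega b (1 + \Delta h) \le \int_\Omega Va, \qquad
\frac{1}{2\ell} \int_\Omega |\nabla a|^2 + \int_\Omega b^2 \left( 1 + \tfrac12 \Delta h \right) = \int_\Omega Vab.
\]
Since $\Delta h \ge -V$, we obtain from (\ref{L1}) that
\begin{equation} \label{aL1}
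\int_\Omega \left( 1 - a + \ell^{-1} |\nabla a|^2 \right) \le C\theta.
\end{equation}

Let $\zeta \in [0,1]$ be a smooth function of $h$ that is one for $h \le 2$ and zero for $h \ge \frac52$. Then $|\nabla \zeta| + |\cL_+ \zeta^2| \le C$. Since $\cL_+ a^2 \ge 2Va^2 - 2 + \ell^{-1} |\nabla a|^2$, absorbing the cross term gives $\cL_+(\zeta^2 a^2) \ge 2V\zeta^2 a^2 - C$. Therefore
\[
\int \zeta^2 a^2 \cL_- V = \int V \left( \cL_+(\zeta^2 a^2) + \zeta^2 a^2 \Delta h \right)
\ge \int \zeta^2 a^2 V^2 - C \int_\Omega V.
\]
Comparing with (\ref{Veq}) and (\ref{L1}), we get the key estimate
\begin{equation} \label{L2}
\int \zeta^2 a^2 \left( V^2 + |T|^2 \right) \le C\theta.
\end{equation}

{\em Step 5: derivatives of the amplitude.} It remains to bound
\[
Y = \int \zeta^4 \left( \langle \nabla h, \nabla a \rangle^2 + \ell^{-2} (\Delta a)^2 \right).
\]
By (\ref{aeq}), (\ref{aL1}) and (\ref{L2}), $\int \zeta^4 (\cL_+ a)^2 \le C\theta$. We expand the square and use
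\[
\langle \nabla h, \nabla a \rangle \Delta a =
\dv \left( \langle \nabla h, \nabla a \rangle \nabla a - \tfrac12 |\nabla a|^2 \nabla h \right)
- \nabla^2 h(\nabla a, \nabla a) + \tfrac12 |\nabla a|^2 \Delta h.
\]
With $I = \int \zeta^4 a^{-2} |\nabla a|^4$, it follows from (\ref{aL1}) and (\ref{L2}) that
\[
Y \le C\theta + C\ell^{-1} \int \zeta^4 |T| |\nabla a|^2 \le C\theta + C\ell^{-1} \sqrt{\theta I}.
\]
Integration by parts gives $I = \int a^{-1} \dv(\zeta^4 |\nabla a|^2 \nabla a)$. By the Cauchy--Schwarz inequality, and then the integrated Bochner formula,
\[
I \le C \int \zeta^4 |\nabla^2 a|^2 + C \int_\Omega |\nabla a|^2
\le C \int \zeta^4 (\Delta a)^2 + C \int_\Omega |\nabla a|^2 \le C\ell^2 (Y + \theta).
\]
Hence $Y \le C\theta + C\sqrt{\theta(Y+\theta)}$, so $Y \le C\theta$. Together with (\ref{L1}), (\ref{aL1}) and (\ref{L2}), this proves (\ref{opticseq}).
\end{proof}

\subsection{Combining the scales} \label{subsec3.2}

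We return to the conventions of Section \ref{sec2}. Fix $\lambda \ge 1$ and a nonreal $z$ with $|z - \lambda| \le \lambda/2$. Put
\[
\tau = \lambda^{-2}, \qquad \sigma = |\operatorname{Im} z|, \qquad L = -\Delta - z^2.
\]
Then $\|L^{-1}\| \le (\lambda\sigma)^{-1}$ on $L^2(M)$. We write $\|\cdot\|$ for the $L^2$-norm and $(f_1,f_2) = \int_M f_1 f_2$, with no complex conjugation. Let $dm_0 = n w_n \mu^{n-1} d\mu$ on $[0,\infty)$.

In this subsection, $s$ ranges over the numbers $2^i/\lambda \le 1$ with $i \ge 0$. The smallest is $s_0 = \lambda^{-1}$ and the largest is some $s_1 \in (\frac12, 1]$. Put
\[
\theta(x,s) = \vartheta(x,s^2) + \vartheta(x,s^2/c_0), \qquad
\Theta(x) = \sum_s s^{-1} e^{-\sigma s/4} \theta(x,s).
\]
By Proposition \ref{deficit}, for any dimensional constant $C'$ we have
\begin{equation} \label{Theta}
\int_{B(o,C')} \Theta \le C \sum_s s^{1/2} e^{-\sigma s/4} \le C\sigma^{-1/2}.
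\end{equation}

\begin{proposition} \label{parametrix}
Suppose that $\vol B(x,1) \ge v$. Put $r = d(x,\cdot)$ and $\phi = H_\tau(x,\cdot)$. There is a $C^2$-function $\psi$ supported in $B(x,C_0)$, where $C_0 = C_0(n)$, such that
\begin{gather}
|\psi| \le C\lambda^{n-2} (1 + \lambda r)^{-(n-1)/2} e^{-c\sigma r}, \label{p1} \\
\| L\psi - \phi \|^2 \le C\lambda^{n-1} \Theta(x). \label{p2}
\end{gather}
Furthermore,
\begin{equation} \label{p3}
\left| (\phi, L^{-1}\phi) - \int_0^\infty \frac{e^{-2\tau\mu^2}}{\mu^2 - z^2} \, dm_0 \right|
\le C\lambda^{n-2} \sigma^{-1} \Theta(x).
\end{equation}
\end{proposition}
\begin{proof}
Let $L_0 = -\Delta - z^2$ on $\R^n$, and let $\psi^0 = L_0^{-1} G_\tau$, a radial function. When $\lambda = 1$, the kernel of $L_0^{-1}$ is at most $C(r^{1-n} + r^{(1-n)/2}) e^{-\sigma r}$, by the usual bounds on Hankel functions. Convolving with derivatives of the Gaussian and rescaling gives
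\[
|\nabla^j \psi^0| \le C_j \lambda^{n-2+j} (1 + \lambda r)^{-(n-1)/2} e^{-\sigma r}.
\]
Fix a smooth function $\varphi$ that is one on $[0,1]$ and zero on $[2,\infty)$. Put $\varphi_{s_0}(r) = \varphi(r/s_0)$, and $\varphi_s(r) = \varphi(r/s) - \varphi(2r/s)$ for $s > s_0$. Define $k_s$ by $\varphi_s \psi^0 = k_s(r^2/2s^2)$. Put
\[
\ell = \lambda s, \qquad b_s = \lambda^{n-2} \ell^{-(n-1)/2} e^{-\sigma s/2}, \qquad
\epsilon_s = e^{-\sigma s/2} \theta(x,s).
\]
Then $|k_s^{(j)}| \le Cb_s \ell^j$ for $j \le 3$. We extend $k_s$ to negative arguments with the same bounds, by zero if $s > s_0$. Put
\[
l_s(t) = -s^{-2} \left( 2t k_s''(t) + n k_s'(t) \right) - z^2 k_s(t).
\]
On $\R^n$,
\[
l_s(r^2/2s^2) = L_0(\varphi_s \psi^0) = \varphi_s G_\tau - 2 \langle \nabla \varphi_s, \nabla \psi^0 \rangle - \psi^0 \Delta \varphi_s.
\]
It follows that $|l_s| + \ell^{-1} |l_s'| \le Cb_s \lambda/s$ on $[-C,\infty)$.

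Apply Lemma \ref{optics} to the metric $s^{-2} g$, with $\kappa = \kappa_0 s^2$ and the above $\ell$. Call the resulting functions $h_s$, $a_s$ and $W_s$. By Lemma \ref{linear}, the number $\theta$ of Lemma \ref{optics} is at most $C\theta(x,s)$. Put
\[
\widetilde{\psi}_s = k_s(h_s), \qquad \psi_s = a_s \widetilde{\psi}_s, \qquad
\widetilde{\psi} = \sum_s \widetilde{\psi}_s, \qquad \psi = \sum_s \psi_s,
\]
and
\[
\widetilde{E}_s = L\widetilde{\psi}_s - l_s(r^2/2s^2), \qquad E_s = L\psi_s - l_s(r^2/2s^2).
\]
The functions $\widetilde{\psi}_s$, $\psi_s$, $\widetilde{E}_s$ and $E_s$ are supported in $\{h_s \le 2\} \subset B(x,C_0 s)$. If $s > s_0$ then they vanish on $B(x,s/2)$. So the supports have bounded overlap, and (\ref{p1}) holds.

With derivatives taken in the metric $s^{-2}g$, the chain rule gives
\begin{align*}
\widetilde{E}_s &= s^{-2} \left( k_s''(h_s) (2h_s - |\nabla h_s|^2) + k_s'(h_s) (n - \Delta h_s) \right)
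+ l_s(h_s) - l_s(r^2/2s^2), \\
E_s &= a_s \widetilde{E}_s - (1-a_s) \, l_s(r^2/2s^2)
- s^{-2} \left( 2k_s'(h_s) \langle \nabla h_s, \nabla a_s \rangle + k_s(h_s) \Delta a_s \right).
\end{align*}
In particular, $|\widetilde{E}_s| \le Cb_s \lambda s^{-1} W_s$. We also have $|\widetilde{\psi}_s - (\varphi_s \psi^0)(r)| \le Cb_s W_s$, and $G_\tau(r) \le Cb_s \lambda/s$ on the supports above. Note that $b_s^2 s^n = \lambda^{n-3} s e^{-\sigma s}$. So (\ref{opticseq}) gives
\begin{gather} \label{e1}
\|E_s\|^2 \le C\lambda^{n-1} s^{-1} \epsilon_s, \qquad \int_M |\psi \widetilde{E}_s| \le C\lambda^{n-2} \epsilon_s, \\
\|\widetilde{\psi}_s - \psi_s\|^2 \le C\lambda^{n-3} s \, \epsilon_s, \qquad
\int_M G_\tau(r) \, |\widetilde{\psi}_s - (\varphi_s \psi^0)(r)| \le C\lambda^{n-2} \epsilon_s. \label{e2}
\end{gather}

There are two more errors, namely
\[
E_{in} = G_\tau(r) - \phi, \qquad
E_{out} = \left( L_0 ( \varphi(\cdot/s_1) \psi^0 ) - G_\tau \right)(r).
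\]
By Lemma \ref{linear} and (\ref{heat}), $\|E_{in}\|_{L^1} \le C\epsilon_{s_0}$ and $|E_{in}| \le C\lambda^n$. So $E_{in}$ satisfies both bounds in (\ref{e1}), with $s = s_0$. The function $E_{out}$ vanishes for $r < s_1$ and is at most $C\lambda b_{s_1} e^{-r^2/8}$ in absolute value. As $\theta(x,s_1) \ge \frac14$, it satisfies both bounds in (\ref{e1}), with $s = s_1$. Now
\[
E := L\psi - \phi = \sum_s E_s + E_{in} + E_{out}, \qquad
\widetilde{E} := L\widetilde{\psi} - \phi = \sum_s \widetilde{E}_s + E_{in} + E_{out}.
\]
For $j = 0,1,2$ we have $\sum_s s^{j-1} \epsilon_s \le C\sigma^{-j} \Theta(x)$. Bounded overlap gives (\ref{p2}), and also $\|\widetilde{\psi} - \psi\|^2 \le C\lambda^{n-3} \sigma^{-2} \Theta(x)$.

Since $L^{-1}\phi = \widetilde{\psi} - L^{-1}\widetilde{E} = \psi - L^{-1}E$, and $L^{-1}$ is symmetric for $(\cdot,\cdot)$,
\[
(\phi, L^{-1}\phi) = (\phi, \widetilde{\psi}) - (\psi, \widetilde{E}) + (E, \widetilde{\psi} - \psi) + (E, L^{-1}E).
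\]
Each of the last three terms is $O(\lambda^{n-2} \sigma^{-1} \Theta(x))$. In the first term we make four replacements in turn: $\phi$ by $G_\tau(r)$, then $\widetilde{\psi}$ by $\varphi(r/s_1) \psi^0(r)$, then this by $\psi^0(r)$, and finally $S_x(r)$ by $n\omega_n r^{n-1}$. The second is controlled by (\ref{e2}), the third by Gaussian decay, and the other two by Lemma \ref{linear}. The total error is $O(\lambda^{n-2} \sum_s \epsilon_s)$. What remains is $\int_{\R^n} G_\tau \psi^0$, which equals the integral in (\ref{p3}) by Plancherel's theorem.
\end{proof}

\section{Covering by noncollapsed balls} \label{sec4}

The purpose of this section is the following theorem. Subsection \ref{subsec4.1} treats balls that are close to $\R^{n-1}$. Subsection \ref{subsec4.2} shows that such balls account for almost all of a collapsed limit space, and finishes the proof.

A ball $B(x,\rho)$ in an $n$-manifold is {\em $v$-thick} if its volume is at least $v\rho^n$. The {\em content} of a family of balls with radii $\rho_i$ is $\sum_i \rho_i^{n-1}$. Constants in this section depend only on $n$.

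\begin{theorem} \label{cover}
There are $v_0(n) > 0$ and $C(n)$ such that if $\Ric_M \ge -1$ and $s \in (0,1]$, then each unit ball in $M$ has a cover of content at most $C$ by balls with radii in $[s,1]$, each of which either has radius $s$ or is $v_0$-thick.
\end{theorem}

This is a uniform version of the Cheeger--Colding theorem that collapsed limits have Hausdorff dimension at most $n-1$ \cite{CC1}.

Let $\cX$ be the class of pointed limits, with renormalized measure $\mathfrak{m}$, of sequences $(M_i^n, o_i)$ with $\Ric \ge -1$ and $\vol B(o_i,1) \to 0$. Its members are $\RCD(-1,n)$ spaces. The class is closed under limits, changes of basepoint and magnification. It does not contain $\R^n$, by volume convergence \cite{Colding}.

A harmonic map $u : B(x,\rho) \to \R^{n-1}$ is {\em $\delta$-splitting} if $|\nabla u| \le C_n$ and the mean of $|\Gamma_u - I| + \rho^2 |\nabla^2 u|^2$ is at most $\delta$. We use the following known results.

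\begin{enumerate}
\item[(R1)] An $\RCD(0,N)$ space that contains a line is $\R \times Y$ as a metric measure space. Here $Y$ is $\RCD(0,N-1)$ or a point, and is a point if $N < 2$ \cite{GigliS}. The same holds if the space carries a harmonic function whose gradient has norm one \cite[Lemma 1.21]{ABS}.
\item[(R2)] If $\RCD(-1/i,n)$ spaces $(X_i,x_i)$ converge to $\R^{n-1}$, then for fixed $\rho$ and $\delta$, the ball $B(x_i,\rho)$ has a $\delta$-splitting map for large $i$. Conversely, suppose that such spaces converge to $X$, and that $u_i$ is $\frac{1}{i}$-splitting on $B(x_i,\rho)$ for $1 \le \rho \le i$. Then $X = \R^{n-1} \times Y$, and $u_i - u_i(x_i)$ subconverges locally uniformly to the projection \cite[Section 3]{BPS}.
\item[(R3)] If $X$ is $\RCD(0,n)$ and $\rho^{-n} \mathfrak{m}(B(y,\rho))$ is independent of $\rho$, then $X$ is a metric cone with vertex $y$ \cite{DG}. If $\R^j \times C(Z)$ is also a cone about a point outside $\R^j \times \{0\}$, then it splits off $\R^{j+1}$ \cite{CN13}.
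\item[(R4)] On an $\RCD(K,N)$ space, the Laplacian of $d(o,\cdot)$ is a Radon measure away from $o$ \cite{GigliD}.
\end{enumerate}

Let $\cH^j$ be Hausdorff measure. Let $\cH_\infty(S)$ be the infimum of the contents of the covers of $S$. We need the density theorems \cite[2.10.19]{Federer}. For any set $S$,
\begin{equation} \label{density}
\limsup_{\rho \to 0} \rho^{1-n} \cH_\infty(S \cap B(y,\rho)) \ge c > 0
\end{equation}
at $\cH^{n-1}$-almost every $y \in S$. For a Radon measure $\mu$, we have $\mu(B(y,\rho)) = O(\rho^j)$ at $\cH^j$-almost every $y$.

We will repeatedly use this observation:
\begin{equation} \label{star}
\text{If } X \in \cX \text{ is } \RCD(0,n) \text{ and splits off } \R^{n-1}, \text{ then } X = \R^{n-1}.
\end{equation}
Otherwise the remaining factor contains a geodesic segment, and by (R1) some tangent cone of $X$ is $\R^n$. Also by (R1), the measure on $X$ in (\ref{star}) is a multiple of Lebesgue measure.

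\subsection{Balls of codimension one} \label{subsec4.1}

Let $X$ be either a closed $n$-manifold with $\Ric \ge -1$ or a member of $\cX$. Call $B(x,\rho)$ {\em $\epsilon$-flat} if $\rho^2 < \epsilon$ and the pointed Gromov--Hausdorff distance from $B(x,\rho/\epsilon)$ to the ball of the same radius in $\R^{n-1}$ is less than $\epsilon\rho$. This is an open condition on $(X,x,\rho)$.

The next lemma uses the weighted maximal function argument of \cite{BPS}. Stopping at the scale where a splitting map ceases to be biLipschitz is an idea of Kapovitch and Wilking \cite{KW}; see also \cite[Proposition 4.4]{Antonelli}.

\begin{lemma} \label{flat}
There is a $v_1(n) > 0$, and for each $\delta > 0$ an $\epsilon(\delta) > 0$, such that the following holds. If $B(x,\rho)$ is $\epsilon(\delta)$-flat and $0 \le s < \rho$, then there are a Borel set $G \subset B(x,\rho)$ and a $C$-Lipschitz map $u : G \to \R^{n-1}$ with these properties.
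\begin{enumerate}
\item $B(x,\rho) - G$ has a cover of content at most $\delta \rho^{n-1}$ by balls of radius greater than $s$.
\item If $y,y' \in G$ and $t = d(y,y') > s$, while $|u(y) - u(y')| \le t/2$, then $X$ is an $n$-manifold and $B(y,t)$ is $v_1$-thick.
\item If $X \in \cX$ and $s = 0$, then $\cH^{n-1}(G) < \infty$ and all tangent cones at points of $G$ are $\R^{n-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
First, there are $\delta_0, v_1 > 0$ such that the implication in (2) holds whenever $X$ is $\RCD(-\delta_0 t^{-2}, n)$ and $u$ is $\delta_0$-splitting on $B(y,t')$ for $t \le t' \le t/\delta_0$. If not, rescale a sequence of counterexamples to have $t = 1$. A limit lies in $\cX$. By (R2) and (\ref{star}), the limit map is an isometry, which is a contradiction.

Now rescale so that $\rho = 1$. By (R2) there is an $\epsilon'$-splitting map $u$ on $B(x,4/\delta_0)$, with $\epsilon'$ as small as we like. Let $G$ be the set of $y \in B(x,1)$ such that
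\[
t \int_{B(y,t)} |\nabla^2 u|^2 \, d\mathfrak{m} \le \sqrt{\epsilon'} \, \mathfrak{m}(B(y,t)) \qquad \text{for all } t \in (s,1].
\]
By the Vitali lemma, $B(x,1) - G$ is covered by balls $B(y_j,5t_j)$, where the $B(y_j,t_j)$ are disjoint and violate this inequality. Volume comparison gives
\[
\sum_j t_j^{n-1} \le C \sum_j \frac{\mathfrak{m}(B(y_j,t_j))}{t_j \, \mathfrak{m}(B(x,1))} \le C\sqrt{\epsilon'}.
\]
This proves (1). For $y \in G$ and $s < t \le \frac12$, the Poincar\'e inequality bounds the mean oscillation of $\Gamma_u$ on $B(y,t)$ by $C(\epsilon')^{1/4} t^{1/2}$. This is summable over dyadic $t$. So $u$ is $C(\epsilon')^{1/4}$-splitting on $B(y,t)$ for all $s < t \le 2/\delta_0$, and (2) follows.

In case (3), the map $u$ is biLipschitz on $G$ by (2). At $y \in G$, the means of $\Gamma_u$ on $B(y,t)$ converge to an invertible matrix as $t \to 0$. After a linear change, $u$ is $o(1)$-splitting on $B(y,t)$. Now (R2) and (\ref{star}) identify the tangent cones.
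\end{proof}

\subsection{Collapsed limits} \label{subsec4.2}

For $y \in X \in \cX$, volume comparison shows that the density $\lim_{\rho \to 0} \rho^{-n} \mathfrak{m}(B(y,\rho))$ exists in $(0,\infty]$.

\begin{lemma} \label{infinite}
The density is infinite at $\cH^{n-1}$-almost every point of $X$.
\end{lemma}
\begin{proof}
Suppose not. For each $i$ there are $t_i \in (0,1)$ and a set $S_i$ with $\cH^{n-1}(S_i) > 0$ such that for $y \in S_i$, the function $\rho^{-n} \mathfrak{m}(B(y,\rho))$ varies by a factor of at most $1 + \frac{1}{i}$ on $(0,t_i]$. By (\ref{density}), there are $y_i \in S_i$ and $\rho_i \le t_i/i$ with $\cH_\infty(S_i \cap B(y_i,\rho_i)) \ge c\rho_i^{n-1}$.

Rescale by $\rho_i^{-1}$ and pass to a limit. We get an $\RCD(0,n)$ space $X' \in \cX$ and a compact limit set $S'$. Since $\cH_\infty$ is upper semicontinuous under Hausdorff convergence, $\cH^{n-1}(S') > 0$. At each $y \in S'$, the ratio $\rho^{-n} \mathfrak{m}(B(y,\rho))$ is constant. By (R3), $X' = \R^j \times C(Z)$ with $S' \subset \R^j \times \{0\}$. So $j \ge n-1$, and $X' = \R^{n-1}$ by (\ref{star}). This contradicts the volume growth at points of $S'$.
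\end{proof}

\begin{proposition} \label{limitcover}
If $X \in \cX$ and $\delta > 0$, then each compact subset of $X$ has a finite cover by balls $B(x_j,\rho_j)$ with $\rho_j < \delta$, for which there are numbers $\delta_j \in (0,1]$ satisfying
\begin{enumerate}
\item $\sum_j \delta_j \rho_j^{n-1} < \delta$, and
\item $B(x_j,\rho_j)$ is $\epsilon(\delta_j)$-flat whenever $\delta_j < 1$.
\end{enumerate}
The $\delta_j$ can be taken to be rational.
\end{proposition}
\begin{proof}
Apply Lemma \ref{flat} with $s = 0$, for every rational $\delta' > 0$, to all $\epsilon(\delta')$-flat balls with rational radius and with center in a fixed countable dense set. This gives countably many sets $G_1, G_2, \ldots$, with union $\cG$.

We first show that the proposition holds for $X$ if $\cH^{n-1}(X - \cG) = 0$. Given $i$ and a rational $\delta_i' > 0$, use Lemma \ref{flat}(3) to split $G_i$ into countably many Borel pieces, such that all balls centered in a given piece with radius below a fixed threshold are $\epsilon(\delta_i')$-flat. It follows that $G_i$ has a cover by small $\epsilon(\delta_i')$-flat balls, of content at most $C\cH^{n-1}(G_i) + 1$. This bound does not depend on $\delta_i'$. Choose $\delta_i'$ so that its product with the bound is less than $2^{-i-1}\delta$. Cover $X - \cG$ by small balls of content less than $\delta/2$, giving them $\delta_j = 1$. Then take a finite subcover.

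We now use downward induction on $k$ to treat the spaces $X = \R^k \times Y$, where $X$ is assumed to be $\RCD(0,n)$ if $k > 0$. The case $k = n-1$ is clear from (\ref{star}), and the case $k = 0$ is the proposition. Let $k \le n-2$. If $Y$ is a point then $\cH^{n-1}(X) = 0$ and we are done.

Otherwise, put $N = n-k$ and let $f$ be the distance function from a point of $Y$. By (R4), $\cH^{N-1}$-almost every $y \in Y$ is different from that point and has $|\Delta f|(B(y,\rho)) = O(\rho^{N-1})$. The product of the exceptional set with $\R^k$ is $\cH^{n-1}$-null. With Lemma \ref{infinite}, we see that for $\cH^{n-1}$-almost every $x = (x',y) \in X$,
\[
\lim_{\rho \to 0} \frac{\rho \, |\Delta f|(B(y,\rho))}{\mathfrak{m}_Y(B(y,\rho))} = 0.
\]
On any tangent cone of $Y$ at such a point $y$, a limit of the functions $(f - f(y))/\rho$ is therefore harmonic, by the stability of the weak Laplacian \cite{AH}. The limit is $1$-Lipschitz, and decreases at unit rate along some ray from each point. So its gradient has norm one almost everywhere \cite{Cheeger}. By (R1), every tangent cone of $X$ at $x$ splits off $\R^{k+1}$.

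Take $\rho_i \to 0$ along which the rescalings at $x$ converge. By induction, the closed unit ball of the limit has a cover as in the proposition. Transplant it to $B(x,\rho_i)$ for large $i$, perturbing the centers and radii into our countable family. Lemma \ref{flat}(1) gives $\cH_\infty(B(x,\rho_i) - \cG) \le \delta \rho_i^{n-1}$. Since $\delta$ is arbitrary, $\cH_\infty(B(x,\rho) - \cG) = o(\rho^{n-1})$. By (\ref{density}), $\cH^{n-1}(X - \cG) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
It suffices to prove a weaker claim, in which we also allow leftover balls of radius greater than $s$ and total content at most $\frac12$. Indeed, we can rescale each leftover ball and apply the claim again. The leftover content is halved each time, so the process stops, with total content at most $2C$.

Suppose that the claim fails for $B(o_i,1) \subset M_i$ and $s_i$, with $v_0 = 1/i$ and $C = i$. Then $s_i \to 0$, since otherwise boundedly many balls of radius $s_i$ would do. Also $\vol B(o_i,1) \to 0$, since otherwise the ball itself would do. Pass to a limit $(X,o) \in \cX$. Apply Proposition \ref{limitcover} to the closed unit ball with $\delta = \frac{1}{10}$, and transplant the cover to $M_i$. Apply Lemma \ref{flat}, with $s = s_i$, to the balls with $\delta_j < 1$. The leftover balls are those with $\delta_j = 1$ and those from Lemma \ref{flat}(1).

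It remains to cover each of the finitely many sets $G \subset B(x,\rho)$. For $y \in G$, let $t(y) \le 2\rho$ be the supremum of $s_i$ and the numbers $d(y,y')$, where $y' \in G$ and $|u(y) - u(y')| \le d(y,y')/2$. Either $t(y) = s_i$ or $B(y,t(y))$ is $v_1$-thick. Choose disjoint balls $B(y_l,t(y_l))$ whose fivefold enlargements cover $G$. For $l \ne l'$ we have
\[
|u(y_l) - u(y_{l'})| > \tfrac12 d(y_l,y_{l'}) \ge \tfrac12 \left( t(y_l) + t(y_{l'}) \right).
\]
Comparing volumes in $\R^{n-1}$ gives $\sum_l t(y_l)^{n-1} \le C\rho^{n-1}$. Each enlarged ball is either $5^{-n} v_1$-thick or is covered by boundedly many balls of radius $s_i$. These bounds do not depend on $i$, which is a contradiction.
\end{proof}

\section{Eigenvalue estimates} \label{sec5}

Subsection \ref{subsec5.1} proves a local Weyl law on a thick ball. Subsection \ref{subsec5.2} sums it over the cover from Theorem \ref{cover}. Subsection \ref{subsec5.3} has the examples promised in Remark \ref{sharp}.

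Let $\Pi$ be the spectral projection of $\triangle_p$ for the interval $(0,\Lambda^2]$. Let $e_p(x,\Lambda)$ be the trace of its kernel at $(x,x)$, so that $N_p(\Lambda) = \int_M e_p(x,\Lambda) \, dx$.

\subsection{Noncollapsing case} \label{subsec5.1}

We keep the assumptions of Section \ref{sec2}, and the function $\chi$ of Subsection \ref{subsec2.2}.

\begin{proposition} \label{local}
For $\Lambda \ge 1$,
\begin{gather}
\int_{B(o,1)} \left| e_0(x,\Lambda) - w_n \Lambda^n \right| dx \le C\Lambda^{n-1}, \label{local0} \\
\int_M \chi^2 e_p(x,\Lambda) \, dx \ge \binom{n}{p} w_n \Lambda^n \int_M \chi^2 - C\Lambda^{n-1}. \label{localp}
\end{gather}
\end{proposition}

We begin with a single spectral window. For a function $F$, write $F(x,y) = F_x(y)$ for the kernel of $F(\sqrt{-\Delta})$. Put $B = B(o,1)$ and $B' = B(o,C_0+1)$.

\begin{lemma} \label{window}
Suppose that $1 \le \eta \le \lambda/4$. Let $F$ be a smooth real function supported in $[\lambda-\eta, \lambda+\eta]$, with $|F^{(j)}| \le C\eta^{-j}$ for $j \le 3$. Then the first two of the following quantities are at most $C\lambda^{n-1} \eta^{-1/2}$. So is the third, if $\lambda + \eta \le \Lambda$.
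\begin{enumerate}
\item $\int_B \left| F(x,x) - \int F \, dm_0 \right| dx$.
\item $\int_B \int_{M - B'} F(x,y)^2 \, dy \, dx$.
\item $\sum_{j \in J(\eta)} \int_{B'} \| (1 - \Pi)(F_x \xi_j) \|^2 \, dx$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the notation of Subsection \ref{subsec3.2}, and write $\phi_x = H_\tau(x,\cdot)$. Put $F_1(\mu) = e^{2\tau\mu^2} F(\mu)$. Its second-order Taylor expansion, cut off in $\operatorname{Im} z$, is an extension $\widetilde{F}$ supported in $\{|\operatorname{Re} z - \lambda| \le \eta, \ \sigma \le \eta\}$, with $|\overline{\partial} \widetilde{F}| \le C\eta^{-3} \sigma^2$. Add the Cauchy--Pompeiu formulas for $F_1(\mu)$ and $F_1(-\mu) = 0$. For $\mu \ge 0$, this gives the Helffer--Sj\"ostrand representation
\begin{equation} \label{HS}
F_1(\mu) = \int \frac{d\mathfrak{n}(z)}{\mu^2 - z^2}, \qquad
\int \sigma^{-3/2} \, |d\mathfrak{n}| \le C\lambda \eta^{-1/2},
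\end{equation}
where $d\mathfrak{n}$ is $\frac{2z}{\pi} \overline{\partial} \widetilde{F}$ times area measure. Since $F(x,x) = \int (\phi_x, L^{-1}\phi_x) \, d\mathfrak{n}$, part (1) follows from (\ref{p3}) and (\ref{Theta}).

For (2), use (\ref{HS}) for $e^{\tau\mu^2} F$ instead, so that $F_x = \int L^{-1}\phi_x \, d\mathfrak{n}$. If $x \in B$ then the function $\psi$ of Proposition \ref{parametrix} vanishes outside $B'$. By (\ref{p2}) and (\ref{Theta}),
\[
\int_B \int_{M-B'} |L^{-1}\phi_x|^2 \, dy \, dx \le C\lambda^{n-3} \sigma^{-5/2} \le C\lambda^{n-3} \eta^{1/2} \sigma^{-3}.
\]
Now (2) follows from Minkowski's inequality.

For (3), return to $F_1$. Given $x \in B'$, put $\phi' = P_\tau \phi_x$, $\psi' = P_\tau \psi$ and $E' = L\psi' - \phi'$. Then $F_x = F_1(\sqrt{-\Delta}) \phi'$ and $\|E'\|^2 \le C\lambda^{n-1} \Theta(x)$. Let $\Psi_x$ be the right side of (\ref{p1}) on $B(x,C_0)$, and zero elsewhere. By (\ref{reverse}), $\lambda^2 |\psi'|^2 + |\nabla \psi'|^2 \le C\lambda^2 P_\tau(\Psi_x^2)$. By Bishop's inequality, for every $y$,
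\begin{equation} \label{Psi}
\int_M \lambda^2 P_\tau(\Psi_x^2)(y) \, dx \le \sup_{y'} \int_M \lambda^2 \Psi_x(y')^2 \, dx \le C\lambda^{n-1} \sigma^{-1}.
\end{equation}

Put $\cD = d + d^*$. For a Lipschitz $p$-form $\xi$, the Leibniz rule gives, as distributions,
\[
(\cD^2 - z^2)(\psi' \xi) = (\phi' + E') \xi + \cD(\psi' \cD\xi) + O(|\nabla \psi'| \, |\nabla \xi|).
\]
We have $\|(\cD^2 - z^2)^{-1}\| \le (\lambda\sigma)^{-1}$ and $\|(\cD^2 - z^2)^{-1} \cD\| \le \sigma^{-1}$. Also $L^{-1}\phi' = \psi' - L^{-1}E'$. So the form
\[
K_{x,j}(z) = (\cD^2 - z^2)^{-1} (\phi' \xi_j) - (L^{-1}\phi') \, \xi_j
\]
satisfies
\[
\|K_{x,j}(z)\| \le \frac{C}{\lambda\sigma} \left( \|E' \xi_j\| +
\left\| (\lambda |\psi'| + |\nabla \psi'|) \nabla \xi_j \right\| \right) + \|(L^{-1}E') \, \xi_j\|.
\]
Note that $\sum_j |\xi_j|^2 \le \binom{n}{p}$. By (\ref{Theta}), (\ref{Psi}) and Proposition \ref{frames}(2),
\[
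\sum_{j \in J(\eta)} \int_{B'} \|K_{x,j}(z)\|^2 \, dx
\le \frac{C\lambda^{n-1}}{\lambda^2 \sigma^2} \left( \sigma^{-1/2} + \sigma^{-1} \eta^{1/2} \right)
\le C\lambda^{n-3} \eta^{1/2} \sigma^{-3}.
\]
Finally, $\int K_{x,j} \, d\mathfrak{n} = F_1(\sqrt{\triangle_p})(\phi' \xi_j) - F_x \xi_j$. The first term on the right lies in the range of $\Pi$. So (3) follows from Minkowski's inequality and (\ref{HS}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Choose a smooth real $\varphi$, supported in $[-1,1]$, with $\sum_{i \in \Z} \varphi(t-i)^2 = 1$. On $(0,\Lambda)$, put
\[
F_i(\mu) = \varphi \left( 100 \log \frac{\mu}{\Lambda - \mu} - i \right),
\]
and extend it by zero. Then $F_i$ is supported in an interval $[\lambda_i - \eta_i, \lambda_i + \eta_i] \subset (0,\Lambda)$, where $\eta_i \le \lambda_i/4$ and $\eta_i$ is comparable to $\Lambda e^{-|i|/100}$. Keep only those $i$ with $\eta_i \ge 1$. Lemma \ref{window} applies to $F_i$ and to $F_i^2$, and $\sum_i \eta_i^{-1/2} \le C$.

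The function $\Phi_\Lambda = \sum_i F_i^2$ is at most one. It equals one on $[C_3, \Lambda - C_3]$, for an absolute constant $C_3$. By Lemma \ref{window}(1),
\[
\int_B |\Phi_\Lambda(x,x) - w_n \Lambda^n| \, dx \le C\Lambda^{n-1}.
\]
We have $\Phi_\Lambda \le 1_{(0,\Lambda]} \le 1_{[0,C_3]} + \Phi_{\Lambda + C_3}$. The diagonal of the kernel for $1_{[0,C_3]}$ is at most $CH_1(x,x) \le C$ on $B$. This proves (\ref{local0}).

Let $\omega$ be a $p$-form. Since $\Phi_\Lambda \le 1$, the spectral theorem and (\ref{bessel}) give
\[
\sum_{i,j} \int_M \langle \omega, F_{i,x} \xi_j \rangle_{L^2}^2 \, dx
= \sum_{i,j} \left\| F_i(\sqrt{-\Delta}) \langle \omega, \xi_j \rangle \right\|^2
\le \int_M \chi^2 |\omega|^2.
\]
Sum this over an orthonormal basis of the range of $\Pi$, and discard some terms. We get
\begin{equation} \label{sum}
\int_M \chi^2 e_p(x,\Lambda) \, dx \ge \sum_i \sum_{j \in J(\eta_i)} \int_{B'} \|\Pi(F_{i,x} \xi_j)\|^2 \, dx.
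\end{equation}
By Lemma \ref{window}(3) and (2), we can remove $\Pi$ from the $i^{th}$ term and then replace $B'$ by $M$, at a cost of $C\Lambda^{n-1} \eta_i^{-1/2}$. The term becomes
\[
\int_M (F_i^2)(y,y) \sum_{j \in J(\eta_i)} |\xi_j(y)|^2 \, dy.
\]
Use Lemma \ref{window}(1), Proposition \ref{frames}(1) and $\int F_i^2 \, dm_0 \le C\Lambda^{n-1} \eta_i$. They show that this is at least
\[
\binom{n}{p} \int F_i^2 \, dm_0 \int_M \chi^2 - C\Lambda^{n-1} \eta_i^{-1/2}.
\]
Summing over $i$ in (\ref{sum}) proves (\ref{localp}).
\end{proof}

\subsection{General case} \label{subsec5.2}

\begin{proof}[Proof of Theorem \ref{count}]
Constants now depend only on $n$. Rescale so that $R^{-2} = \kappa_0/36$. Then $M$ is covered by $CP$ unit balls, and $\vol(M) \le CP$. If $\Lambda \le 1$ then (\ref{lowercount}) is trivial, and (\ref{twosided}) follows from the case $\Lambda = 1$. So assume that $\Lambda \ge 1$.

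Apply Theorem \ref{cover} with $s = \Lambda^{-1}$, and then the Vitali lemma. We obtain disjoint balls $B(o_i,R_i)$, with $1 \ge R_1 \ge R_2 \ge \ldots \ge s$, whose fivefold enlargements cover $M$. They satisfy
\begin{equation} \label{content}
\sum_i R_i^{n-1} \le CP,
\end{equation}
and each one either is $v_0$-thick or has radius $s$.

Let $\gamma_i : M \to [0,\frac{\pi}{2}]$ be a $C/R_i$-Lipschitz function that is $\frac{\pi}{2}$ on $B(o_i,5R_i)$ and vanishes outside $B_i = B(o_i,6R_i)$. Let $\chi_i$ be the function called $f_i$ in (\ref{angles}). Then $\sum_i \chi_i^2 = 1$. Each point lies in boundedly many $B_l$ of each dyadic size, so $|\nabla \chi_i| \le \sum_{l \le i} |\nabla \gamma_l| \le C/R_i$. We claim that
\begin{gather*}
\int_{B_i} |e_0(x,\Lambda) - w_n \Lambda^n| \, dx \le C(R_i \Lambda)^{n-1}, \\
\int_M \chi_i^2 e_p(x,\Lambda) \, dx \ge \binom{n}{p} w_n \Lambda^n \int_M \chi_i^2 - C(R_i \Lambda)^{n-1}.
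\end{gather*}
For a thick ball, this is Proposition \ref{local} after rescaling $B_i$ to have radius one. If $R_i = s$, it holds because $\Lambda^n \vol(B_i) \le C$ and, by (\ref{heat}),
\[
\int_{B_i} e_0(x,\Lambda) \, dx \le C \int_{B_i} H_{s^2}(x,x) \, dx \le C.
\]
Now sum over $i$ and use (\ref{content}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write (\ref{lowercount}) as $N_p(\Lambda) \ge a\Lambda^{n-1} (\Lambda - b)$, where $a = \binom{n}{p} w_n \vol(M)$ and $b = C_n PR^{n-1}/a$. If $\Lambda = (k/a)^{1/n} + b$ then $N_p(\Lambda) \ge k$, so $\sqrt{\lambda_{k,p}} \le \Lambda$.
\end{proof}

\subsection{Sharpness} \label{subsec5.3}

\begin{example}
On the unit sphere $S^n$, the positive eigenvalues of $\triangle_p$ have the form $(l+q)(l+n-1-q)$, with $l \ge 1$ and $q \in \{p-1,p\}$ \cite{IT}. Their square roots are $l + \frac{n-1}{2} + O(l^{-1})$. So $N_p$ is constant on consecutive intervals of length $1 - o(1)$.

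Suppose that the last term of (\ref{maineq}) could be replaced by $o(1)$ as $k \to \infty$. With $a$ as above, we would have $N_p(\Lambda) - a\Lambda^n \ge -o(\Lambda^{n-1})$. Then $N_p(\Lambda) - a\Lambda^n \ge c\Lambda^{n-1}$ on the first half of each interval, for large $\Lambda$. The heat trace of $\triangle_p$ would exceed its leading term by $ct^{-(n-1)/2}$ as $t \to 0$. But on a closed manifold the difference is $O(t^{-(n-2)/2})$.
\end{example}

\begin{example}
Let $M$ be the flat torus $(\R/L\Z)^{n-1} \times \R/\epsilon\Z$, with $\epsilon \le R \le L$. For the smallest possible $P$, the quantity $PR^{n-1}/\vol(M)$ is comparable to $\epsilon^{-1}$. Fix $t > 0$ and put $\Lambda = 2\pi t/\epsilon$. As $L/\epsilon \to \infty$, the ratio $N_p(\Lambda)/a\Lambda^n$ tends to $f(t)/\omega_n t^n$, where
\[
f(t) = \omega_{n-1} \sum_{j \in \Z} (t^2 - j^2)_+^{(n-1)/2}.
\]
By Poisson summation, as $\tau \to 0$,
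\[
\int_0^\infty 2t e^{-\tau t^2} (f(t) - \omega_n t^n) \, dt
= \frac{1}{\tau} \left( \frac{\pi}{\tau} \right)^{\frac{n-1}{2}}
\left( \sum_{j \in \Z} e^{-\tau j^2} - \sqrt{\frac{\pi}{\tau}} \right) \longrightarrow 0.
\]
Since $f(t) > \omega_n t^n$ for small $t$, there is some $t$ with $f(t) < \omega_n t^n$. Use this $t$, take $L/\epsilon$ large, and put $k = N_p(\Lambda) + 1$. Then $\sqrt{\lambda_{k,p}} > \Lambda \ge (k/a)^{1/n} + c/\epsilon$, with $c = c(n) > 0$.
\end{example}

\end{document}
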